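\documentclass[letterpaper,12pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\tnorm}[1]{\left\|#1\right\|_{\mathrm{tr}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cls}{\mathsf}
\newcommand{\poly}{\mathit{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\hilb}{\mathcal}
\newcommand{\dens}{\mathbf{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fail}{fail}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Unentangled Competing Provers Capture\\ Alternating Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider games in which two competing provers take turns handing unentangled
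quantum states to a polynomial-time verifier who never replies.
With polynomially many turns, such games characterize $\cls{PSPACE}$ if the
messages are classical, and they stay within $\cls{PSPACE}$ if each prover may
entangle his own messages.
We prove that with unentangled messages they characterize exponential time with
polynomially many alternations, a class that contains $\cls{NEXP}$ and the
whole exponential hierarchy.
More generally, $O(k)$ turns suffice to verify a nondeterministic computation
of length $t$ using messages of about $t^{1/k}$ qubits.
The main step is a protocol in which a short quantum state binds its sender to
an exponentially long string, and the string can then be read without private
coins or feedback from measurements.
The same protocol shows that Arthur--Merlin games with polynomially many
unentangled messages characterize $\cls{NEXP}$.
\end{abstract}

%=============================================================================%

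\section{Introduction} \label{sec:intro}

An \emph{alternating quantum game} is played by two computationally unbounded
provers in front of a polynomial-time quantum verifier.
The \emph{yes-prover} wants the input to be accepted, and the \emph{no-prover}
wants it to be rejected.
They move in turns, and a move consists of choosing a density operator on
polynomially many qubits and giving the verifier one copy of it.
Each prover knows all the density operators chosen so far.
The messages are not entangled with one another or with anything the provers
keep.
The verifier sends nothing, and after the last turn he names the winner by
measuring the tensor product of the messages.

If the moves are strings, a constant number of turns gives the polynomial
hierarchy $\cls{PH}$, and polynomially many turns give $\cls{PSPACE}$
\cite{CKS81}.
If the moves are quantum states, a constant number of turns gives the quantum
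polynomial hierarchy $\cls{QPH}$ of Gharibian, Santha, Sikora, Sundaram and
Yirka \cite{GSSSY22}; see also Refs.~\cite{Yamakami02,AGKR24,GY24,GR25}.
We write $\cls{AQP}$, for alternating quantum polynomial time, when
polynomially many turns are allowed.

Gutoski and Watrous \cite{GW05} began the study of competing quantum provers,
partly in order to learn how quantum information changes the complexity of
solving two-player games.
For their model, in which the verifier converses privately with each prover,
the characterizations found since then agree with the classical ones of Feige
and Kilian \cite{FK97}.
Many turns give $\cls{EXP}$ \cite{GW07} and one round gives $\cls{PSPACE}$
\cite{GutoskiWu13}, just as a single quantum prover gives $\cls{PSPACE}$
\cite{JJUW11}.
Quantum messages also fail to add power to alternation if each prover may
entangle his own messages.
Grewal and Yirka \cite{GY24} showed that polynomially many turns then collapse
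to two, which places the class in $\cls{PSPACE}$ \cite{JW09}.
For unentangled messages much less has been known.
As far as we are aware, the best lower bounds on $\cls{AQP}$ that follow from
earlier work are $\cls{QMA}(2)$, the class of problems with two unentangled
proofs, and $\cls{PSPACE}$, obtained by forcing the moves to be classical as in
Ref.~\cite{GY24}.

Our main result determines this class exactly:
\[
\cls{AQP} = \cls{AEXP}(\poly).
\]
The right side is exponential time with polynomially many alternations.
It contains $\cls{NEXP}$, $\cls{coNEXP}$ and every level of the exponential
hierarchy.
A move of polynomially many qubits is therefore worth as much as the
exponentially long description of that move, although the verifier holds only
one copy of the state.
In particular, unless $\cls{EXP}=\cls{NEXP}$, unentangled games with a silent
verifier are strictly stronger than the fully interactive games of
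Ref.~\cite{GW05}.

We derive this from a trade-off that applies to any number of turns.
An alternating computation of length $t$ with $a$ quantifier blocks can be
verified in $O(a+k)$ turns with messages of $(ak)^{O(1)}t^{1/k}$ qubits.
Thus for every $\varepsilon>0$, each language in $\cls{PH}$ has a constant-turn
game with messages of $O(n^{\varepsilon})$ qubits.
The shortest bounded-error proofs for 3SAT that we know of in earlier work, at
any level of $\cls{QPH}$, are the $\widetilde O(\sqrt n)$-qubit proofs of
Aaronson, Beigi, Drucker, Fefferman and Shor \cite{ABDFS09,HM13}.
We also prove a single-prover version: Arthur--Merlin games with polynomially
many unentangled messages characterize $\cls{NEXP}$.

The closest earlier result is due to Raz \cite{Raz09}, in the form given to it
by Grewal and Kretschmer \cite{GK25}.
It states that three-message interactive proofs with an unentangled prover
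characterize $\cls{NEXP}$.
There the verifier measures a quantum proof, tells the prover part of the
outcome, and keeps the rest secret.
Grewal and Kretschmer show that the power drops to $\cls{QAM}$ if the verifier
sends public coins instead and the last message is classical.
Other characterizations of $\cls{NEXP}$ by short quantum proofs use an
exponentially small gap \cite{Pereszlenyi12}, or promise that the proofs have
nonnegative amplitudes \cite{JW23,BFM24} or are internally separable
\cite{BFLMW24}.
Our games have bounded error, arbitrary states as messages, and no feedback
from measurements.
The price is a growing number of turns, and we do not determine the power of
$\cls{QPH}$ or $\cls{QMA}(2)$.

The key ingredient is a way to read a chosen bit of a long string from a short
quantum state.
As in Ref.~\cite{Raz09}, the honest state is a superposition over the graph of
the low-degree extension of the string.
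Bits are recovered by the usual interpolation along random lines \cite{BF90}.
To find the value at a point of such a line, we reveal the point one coordinate
at a time, in the spirit of the sum-check protocol \cite{LFKN92}, and after
each coordinate we ask the prover for the corresponding restriction of his
state.
A single restriction can be checked with swap tests.
We show that the errors of successive restrictions add up rather than multiply,
because the prover does not know the coordinates still to come.
No low-degree test is needed; obstacles to such tests for quantum states are
studied in Ref.~\cite{AAGW26}.

Section~\ref{sec:defs} defines the games and classes.
Section~\ref{sec:read} presents the reading protocol.
Section~\ref{sec:game} uses it to simulate alternating time when the verifier
has many copies of each move, and Section~\ref{sec:copies} removes that
assumption and derives the main results.
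Section~\ref{sec:single} treats a single prover, and
Section~\ref{sec:conclusion} lists some open questions.

%=============================================================================%

\section{Definitions} \label{sec:defs}

Inputs are binary strings $x$ of length $n$.
We write $\poly$ for the set of polynomially bounded functions
$\mathbb{N}\to\mathbb{N}\setminus\{0\}$ that are computable in time polynomial
in $n$, and we usually omit the argument $n$.
The density operators on a space $\hilb{H}$ form the set $\dens(\hilb{H})$.
We write $\ip{A}{B}=\tr A^{\dagger}B$ and $\tnorm{A}=\tr\sqrt{A^{\dagger}A}$,
and if $\ket{\Psi}$ is a unit vector then $\Psi$ denotes
$\ket{\Psi}\bra{\Psi}$.
The swap test \cite{BCWW01} passes on $\rho\otimes\sigma$ with probability
$(1+\ip{\rho}{\sigma})/2$.
Since $\ip{\rho}{\sigma}$ is at most the squared fidelity of $\rho$ and
$\sigma$, the inequalities of Fuchs and van de Graaf \cite{FvdG99} give the
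following bound.

\begin{fact} \label{fact:trace}
All density operators $\rho,\sigma$ satisfy
$\tnorm{\rho-\sigma}\le 2\sqrt{1-\ip{\rho}{\sigma}}$.
\end{fact}

A verifier for an alternating quantum game is a quantum circuit generated from
$x$ in polynomial time.
It acts on $k$ message registers of $\ell$ qubits each, together with
ancillas.
If $E_x$ is the measurement operator on the messages that corresponds to
acceptance, then the \emph{value} of the game is
\[
\omega(x)=\max_{\rho_1}\,\min_{\rho_2}\,\max_{\rho_3}\,\cdots\;
\ip{E_x}{\rho_1\otimes\rho_2\otimes\cdots\otimes\rho_k},
\]
where each $\rho_i$ ranges over all $\ell$-qubit density operators.
A language $L$ belongs to $\cls{AQ}(k,\ell)$ if there is such a verifier, with
at most $k$ turns and at most $\ell$ qubits per message, for which
$\omega(x)\ge 2/3$ when $x\in L$ and $\omega(x)\le 1/3$ when $x\notin L$.
The class $\cls{AQP}$ is the union of $\cls{AQ}(k,\ell)$ over all
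$k,\ell\in\poly$.
Its error can be made exponentially small by playing the game repeatedly and
taking a majority, because once all moves are fixed the repetitions are in a
product state.
We ignore the exponentially small errors that come from using a finite gate
set or from sampling uniform distributions.

A \emph{strategy} maps the moves made so far to the next move.
It is \emph{pure} if it only ever plays pure states.
It \emph{wins with probability $p$} if, for every sequence of moves by the
opponent, the verifier rules in its favor with probability at least $p$.

We also use an intermediate model.
A \emph{many-copy game} has $K$ moves, which are assigned to the two provers in
some fixed order, not necessarily alternating.
Each move is an $\ell$-qubit density operator $\xi_i$, and the verifier
receives $\xi_1^{\otimes r}\otimes\cdots\otimes\xi_K^{\otimes r}$.
Here $K,\ell,r\in\poly$.

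On the classical side, $\cls{ATIME}(a,t)$ is the class of languages decided in
time $t$ by an alternating Turing machine that starts in an existential state
and alternates at most $a-1$ times.
We always take $a\in\poly$ and $t=2^{\tau}\ge n$ with $\tau\in\poly$.
The union of these classes is $\cls{AEXP}(\poly)$.
We need the succinct form of the Cook--Levin theorem \cite{PY86}, applied to
the deterministic machine that simulates the alternating one when it is given
the choices made in each phase.

\begin{fact} \label{fact:cook}
There is an absolute integer constant $c_0$ such that the following holds for
every $L\in\cls{ATIME}(a,t)$ and all sufficiently long $x$.
There is a 3-CNF formula $\varphi_x$ with $t^{c_0}$ clauses, whose variables
form blocks $w_1,\dots,w_{a+1}$ of size $t^{c_0}$, such that
\[
x\in L \iff \exists w_1\,\forall w_2\,\exists w_3\cdots \mathrm{Q}\,w_a\;
\exists w_{a+1}\;\varphi_x(w_1,\dots,w_{a+1}).
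\]
The first $a$ quantifiers alternate.
Each clause can be computed from $x$ and its index in time polynomial in $n$.
\end{fact}

\noindent
The finitely many shorter inputs can be built into any verifier, and we will
not mention them again.

%=============================================================================%

\section{Reading a Long String from a Quantum State} \label{sec:read}

A superposition over the graph of a function $f$ has few qubits, but measuring
it reveals only the value of $f$ at a random point.
The chance of landing on a particular point is exponentially small.
The chance of matching its first coordinate, on the other hand, is an inverse
polynomial.
So a verifier with polynomially many copies can check a claim about the state
that remains after one coordinate is fixed, and the prover can supply fresh
copies of that state for the next step.
This would be useless if the prover knew the whole point in advance, since he
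could alter the amplitudes at that point without being noticed.
In this section we show that it works when the point is random and is revealed
gradually.

Fix integers $m\ge1$ and $h\ge2$, and let $d=m(h-1)$.
Let $q$ be the least power of two with $q\ge d+2$, so that $q\le 2mh$, and let
$\F$ be the field with $q$ elements.
Fix a set $H\subseteq\F$ of size $h$ and distinct nonzero elements
$\lambda_1,\dots,\lambda_{d+1}\in\F$.
Strings of length $h^m$ will be viewed as functions $w:H^m\to\{0,1\}$.

Let $\hilb{H}_j$ be the space with orthonormal basis
$\{\ket{z,y}:z\in\F^j,\ y\in\F\}$.
A function $f:\F^j\to\F$ defines the state
\[
\ket{f}=q^{-j/2}\sum_{z\in\F^j}\ket{z,f(z)}\in\hilb{H}_j .
\]
For $j\ge1$, $\rho\in\dens(\hilb{H}_j)$ and $z\in\F$, the \emph{restriction} of
$\rho$ to first coordinate $z$ is the positive semidefinite operator
\[
\rho|_z=q\,(\bra{z}\otimes I)\,\rho\,(\ket{z}\otimes I)
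\]
on $\hilb{H}_{j-1}$.
The restriction of the state $\ket{f}$ is the state $\ket{f(z,\cdot)}$.
A \emph{link} is a triple $(\rho,z,\sigma)$ with
$\sigma\in\dens(\hilb{H}_{j-1})$, and its \emph{error} is
$\tnorm{\rho|_z-\sigma}$.
It is \emph{perfect} if its error is zero and $\sigma$ is pure.

A \emph{reading} takes place between an \emph{owner} and a \emph{challenger}.
It starts from a list of at most $Q$ \emph{requests} $(\rho,u)$, where
$\rho\in\dens(\hilb{H}_m)$ is a state that the owner has already chosen and
$u\in H^m$ is an address.
Set
\[
R=\lceil\log_2(40Q)\rceil
\qquad\text{and}\qquad
\delta=\frac{1}{40\,QR\,(d+1)\,m}.
\]
For each request the challenger will choose $R$ \emph{directions} $b\in\F^m$.
Each direction gives rise to $d+1$ \emph{threads}.
The $i$th of them has target $z=u+\lambda_i b$ and initial state
$\rho_0=\rho$.
The reading has stages $j=1,\dots,m$, each consisting of two moves.
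\begin{enumerate}
\item
The challenger announces the $j$th coordinate of every direction.
This determines the $j$th coordinate $z_j$ of every target.
\item
For every thread the owner chooses a state $\rho_j\in\dens(\hilb{H}_{m-j})$,
forming the link $(\rho_{j-1},z_j,\rho_j)$.
In the last stage he names an element $y\in\F$ instead, called the
\emph{value} of the thread, and we set $\rho_m=\ket{y}\bra{y}$.
\end{enumerate}
Each direction then yields a bit.
If its threads have values $y_1,\dots,y_{d+1}$, take the polynomial $P$ of
degree at most $d$ with $P(\lambda_i)=y_i$ for all $i$.
The bit is $0$ if $P(0)=0$ and is $1$ otherwise.
The reading is \emph{valid} if every link has error at most $\delta$ and, for
each request, all $R$ directions yield the same bit.
That bit is the \emph{answer} to the request.

The next theorem says that an honest owner can store any string, and that any
state at all commits its owner to some string.

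\begin{theorem} \label{theorem:read}
Readings have the following two properties.
\begin{enumerate}
\item
Every $w:H^m\to\{0,1\}$ has an encoding as a pure state
$\widehat{w}\in\dens(\hilb{H}_m)$.
If all requested states are such encodings, then the owner has a pure strategy
under which, whatever the challenger does, every link is perfect and every
direction for a request $(\widehat{w},u)$ yields the bit $w(u)$.
\item
Every $\rho\in\dens(\hilb{H}_m)$ determines a string $w_\rho:H^m\to\{0,1\}$.
Fix any requests and any strategy for the owner, and let the directions be
independent and uniformly random.
Then with probability at least $19/20$, either the reading is invalid or every
request $(\rho,u)$ receives the answer $w_\rho(u)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, let $f:\F^m\to\F$ be the polynomial of degree less than $h$
in each variable that agrees with $w$ on $H^m$, and let
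$\widehat{w}=\ket{f}\bra{f}$.
In stage $j$ of the thread with target $z$, the owner plays
$\ket{f(z_1,\dots,z_j,\cdot)}$.
All links are perfect, and the value of the thread is $f(z)$.
The map $\lambda\mapsto f(u+\lambda b)$ is a polynomial of degree at most $d$,
so interpolation gives $P(0)=f(u)=w(u)$.

For the second part, let $g_\rho(z)$ be an element $y\in\F$ that maximizes
$\bra{z,y}\rho\ket{z,y}$, with ties broken in a fixed way.
Let $\beta_\rho(u,b)$ be the bit that the direction $b$ would yield if its
threads had the values $g_\rho(u+\lambda_ib)$.
Choose the bit $w_\rho(u)$ so that $\beta_\rho(u,b)=w_\rho(u)$ for at least
half of all $b\in\F^m$.

Consider one thread, with target $z$, states $\rho_0=\rho,\rho_1,\dots,\rho_m$
and value $y$.
Call it \emph{bad} if all its links have error at most $\delta$ and yet
$y\ne g_\rho(z)$.
We claim that it is bad with probability at most $m\delta$.
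Write $z_{>j}=(z_{j+1},\dots,z_m)$, and define nonnegative vectors
$p_0,\dots,p_m\in\mathbb{R}^{\F}$ by
\[
p_j(v)=q^{m-j}\,\bra{z_{>j},v}\,\rho_j\,\ket{z_{>j},v}.
\]
With $\Delta_j=\rho_{j-1}|_{z_j}-\rho_j$, the definition of restriction gives
\[
p_{j-1}(v)-p_j(v)=q^{m-j}\,\bra{z_{>j},v}\,\Delta_j\,\ket{z_{>j},v}.
\]
Condition on everything the challenger announces in stages $1,\dots,j$, for all
directions.
This fixes $\Delta_j$.
It leaves $z_{>j}$ uniform on $\F^{m-j}$, because $z=u+\lambda_ib$ with
$\lambda_i\neq0$.
The conditional expectation of $\|p_{j-1}-p_j\|_1$ is therefore the sum of the
absolute values of the diagonal entries of $\Delta_j$, which is at most
$\tnorm{\Delta_j}$.
Hence the random variable
\[
Z=\sum_{j=1}^m \mathbf{1}\bigl[\tnorm{\Delta_j}\le\delta\bigr]\;
\|p_{j-1}-p_j\|_1
\]
satisfies $\Ex Z\le m\delta$.
Suppose the thread is bad.
Then all the indicators equal one, $p_m$ is the standard basis vector indexed
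by $y$, and $p_0(g_\rho(z))\ge p_0(y)$.
It follows that
\[
Z\;\ge\;\|p_0-p_m\|_1\;\ge\;|1-p_0(y)|+p_0(g_\rho(z))\;\ge\;1 .
\]
Markov's inequality proves the claim.

There are at most $QR(d+1)$ threads, so some thread is bad with probability at
most $QR(d+1)m\delta=1/40$.
If the reading is valid and no thread is bad, then each direction $b$ for a
request $(\rho,u)$ yields $\beta_\rho(u,b)$.
In that case a wrong answer requires $\beta_\rho(u,b)\ne w_\rho(u)$ for all $R$
directions of some request.
This has probability at most $Q2^{-R}\le1/40$.
\end{proof}

To decide whether a reading is valid, the verifier needs a test for links.

\begin{lemma} \label{lemma:link}
For $\delta,\gamma\in(0,1/2]$ there is an efficient test that uses $z$ and
$O(q^2\delta^{-4}\log(1/\gamma))$ copies of each of $\rho$ and $\sigma$.
It accepts with probability at least $1-\gamma$ if the link $(\rho,z,\sigma)$
is perfect, and it rejects with probability at least $1-\gamma$ if the error of
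the link exceeds $\delta$.
\end{lemma}

\begin{proof}
Let $A=\rho|_z$ and $\varepsilon=\delta^2/16$.
Measuring the first coordinate of $\rho$ gives $z$ with probability
$(\tr A)/q$.
A swap test between $\rho$ and $\ket{z}\bra{z}\otimes\sigma$ passes with
probability $(1+\ip{A}{\sigma}/q)/2$.
By Hoeffding's inequality, the given copies suffice to estimate both $\tr A$
and $\ip{A}{\sigma}$ to within $\varepsilon/2$, except with probability
$\gamma$.
The test accepts if the first estimate is at most $1+\varepsilon/2$ and the
second is at least $1-\varepsilon/2$.

Assume the estimates are accurate.
For a perfect link both quantities equal one, so the test accepts.
Conversely, if it accepts then
$1-\varepsilon\le\ip{A}{\sigma}\le\tr A\le1+\varepsilon$.
The density operator $A'=A/\tr A$ then satisfies $\tnorm{A-A'}\le\varepsilon$
and $\ip{A'}{\sigma}\ge1-2\varepsilon$.
By Fact~\ref{fact:trace},
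$\tnorm{A-\sigma}\le\varepsilon+2\sqrt{2\varepsilon}\le4\sqrt{\varepsilon}
=\delta$.
\end{proof}

%=============================================================================%

\section{A Many-Copy Game for Alternating Time} \label{sec:game}

We now let the provers play out the quantified formula of Fact~\ref{fact:cook},
with a quantum state standing in for each block of variables.
The verifier cannot announce random coins, but he does not need to, since each
prover can act as the challenger for the other.

\begin{theorem} \label{theorem:game}
There is an absolute constant $c_1$ with the following property.
Let $L\in\cls{ATIME}(a,2^{\tau})$ and $m\in\poly$, and suppose that
$h=2^{\lceil c_0\tau/m\rceil}$ is polynomially bounded.
Then there is a many-copy game with $K=a+2+4m$ moves and
$\ell,r\le(amh)^{c_1}$ in which one prover has a pure strategy that wins with
probability $9/10$.
This prover is the yes-prover if $x\in L$ and the no-prover if $x\notin L$.
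\end{theorem}

\begin{proof}
Let $\varphi_x$ be as in Fact~\ref{fact:cook}.
Since $h^m\ge2^{c_0\tau}$, the variables of each block can be given addresses
in $H^m$.
The existential blocks belong to the yes-prover and the universal blocks to the
no-prover.
Readings use $Q=3$.
The moves of the game are as follows.
\begin{enumerate}
\item
For $i=1,\dots,a+1$, the owner of the block $w_i$ sends a state in
$\dens(\hilb{H}_m)$.
\item
The no-prover names a clause of $\varphi_x$.
\item
The variables of this clause that belong to the yes-prover are read from the
states of step 1, with the no-prover as challenger.
\item
The remaining variables of the clause are read with the roles exchanged.
\end{enumerate}
Each reading takes $2m$ moves.
A move has a register for each state it is meant to contain, and one
\emph{classical field} for any clause index, coordinates or values.
Every bit string in this field is a legal entry.
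Unused registers are ignored.

A prover may of course send an arbitrary joint state of these registers, so we
fix an interpretation.
The states he has chosen are the reduced states of the individual registers.
The string he has named is the most likely outcome of measuring the classical
field in the standard basis, with ties broken in a fixed way.
In this way every play defines a clause and two readings.

The verifier proceeds as follows, using fresh copies for every measurement.
The first prover to be disqualified loses at once.
\begin{enumerate}
\item[(a)]
Measure each classical field in $r_0=\lceil\log_2(40K)\rceil$ copies.
Disqualify the sender if the outcomes are not all equal, and otherwise use the
common outcome below.
\item[(b)]
Run the test of Lemma~\ref{lemma:link} on every link, with
$1/\gamma=60R(d+1)m$.
The verifier prepares the states $\ket{y}$ of the last stage himself.
Disqualify the owner if a test rejects, or if two directions for one request
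yield different bits.
\item[(c)]
Accept if the answers satisfy the clause, and reject otherwise.
\end{enumerate}
The two states in a link come from different moves, or one of them is prepared
by the verifier, so they are in tensor product as the test requires.
There are at most $3R(d+1)m$ links in all, where $R$ is constant and
$d<q\le2mh$.
The bounds on $\ell$ and $r$ follow, and the verifier runs in polynomial time.

Call the verifier's run \emph{faithful} if step (a) never obtains a unanimous
outcome other than the named string, and step (b) neither rejects a perfect
link nor accepts a link of error greater than $\delta$.
Each string other than the named one has probability at most $1/2$, so the
first kind of mistake has probability at most $K2^{1-r_0}\le1/20$.
If it does not occur, the second kind has probability at most $1/20$ by
Lemma~\ref{lemma:link}.
For every play, the run is therefore faithful with probability at least $9/10$.

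Let $P$ be the prover who has a winning strategy for the quantified formula.
It remains to give $P$ a pure strategy that wins every faithful run.
He always puts standard basis states in his classical fields.
In step 1 he regards each state $\rho$ of his opponent as the assignment
$w_\rho$, chooses his own assignments $w$ by his winning strategy, and sends
their encodings $\widehat{w}$.
If $P$ is the yes-prover, the resulting assignment satisfies every clause.
If he is the no-prover, it violates some clause, and he names that clause in
step 2.
As an owner, he follows the first part of Theorem~\ref{theorem:read}.

When $P$ is the challenger, his goal is that the reading be invalid or that
every answer agree with the strings $w_\rho$.
By the second part of Theorem~\ref{theorem:read}, no strategy of the owner
defeats this goal against all choices of directions.
A reading is a game of perfect information with finitely many moves, so
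backward induction shows that the challenger has a strategy that always
achieves the goal.
The prover $P$ follows it.

In a faithful run $P$ is never disqualified.
If his opponent is not disqualified either, then the opponent's reading is
valid, and so all answers agree with the assignment built in step 1.
Step (c) then rules in favor of $P$.
\end{proof}

%=============================================================================%

\section{Removing the Extra Copies} \label{sec:copies}

In an alternating quantum game the verifier gets one copy of each message.
He can ask for many copies inside one message, but a cheating prover may then
entangle or correlate them.
Such a prover might, for example, send a random one of several encodings, so
that his opponent does not know which string to answer.

For a constant number of turns, Grewal and Rudolph \cite{GR25} solve this
problem with a refinement of the disentangler of Jeronimo and Wu \cite{JW24}.
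We need a growing number of turns, with only a constant-factor loss in that
number.
We obtain this by bounding the harm a prover can do in each move by a small
multiple of the probability that he is caught in that move.
The device of ignoring one prover's messages, in order to collect several
unentangled messages from the other, is taken from Refs.~\cite{GY24,GR25}.

Let $\sigma$ and $\sigma'$ be states of $J$ registers each.
The \emph{product test} applies a swap test to each of the $J$ corresponding
pairs of registers, and it passes if all of them pass.
Write $\fail(\sigma,\sigma')$ for the probability that it fails on
$\sigma\otimes\sigma'$.
Expanding the product of the $J$ projections gives
\begin{equation} \label{eq:product}
1-\fail(\sigma,\sigma')=2^{-J}\sum_{S\subseteq\{1,\dots,J\}}
\ip{\sigma_S}{\sigma'_S},
\end{equation}
where $\sigma_S$ is the reduced state of the registers in $S$.
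The following fact is contained in the main theorem of Harrow and Montanaro
\cite{HM13}.

\begin{fact} \label{fact:HM}
There is a positive integer $\kappa$, independent of the number and dimensions
of the registers, such that for every pure state $\ket{\Psi}$ there is a
product state $\ket{\Phi}=\ket{\phi_1}\otimes\cdots\otimes\ket{\phi_J}$ with
$1-\ip{\Phi}{\Psi}\le\kappa\fail(\Psi,\Psi)$.
\end{fact}

Set $\kappa'=8+16\kappa$ and $\nu=1600\kappa'$.
A \emph{batch} consists of $4\nu$ unentangled messages
$\sigma_1,\dots,\sigma_{4\nu}$ of $J$ registers each.
To \emph{screen} a batch, choose $\nu$ disjoint pairs of messages uniformly at
random and run the product test on each pair.
If all the tests pass, output a uniformly random one of the $2\nu$ untested
messages.

\begin{lemma} \label{lemma:screen}
For every batch there is a pure product state $\Phi$ such that
\[
p\,(1-\ip{\Phi}{\pi})\le\frac{1-p}{400},
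\]
where $p$ is the probability that screening passes and $\pi$ is the output
state conditioned on passing.
\end{lemma}

\begin{proof}
We first show that every state $\sigma$ has a pure product state $\Phi$,
depending only on $\sigma$, such that
\begin{equation} \label{eq:mixed}
1-\ip{\Phi}{\sigma'}\le\kappa'\fail(\sigma,\sigma')
\qquad\text{for all }\sigma'.
\end{equation}
Let $\mu$ be the largest eigenvalue of $\sigma$, let $\ket{\Psi}$ be a
corresponding unit eigenvector, and take $\Phi$ from Fact~\ref{fact:HM}.
Let $f=\fail(\sigma,\sigma')$.
We may assume $f\le1/4$, as otherwise \eqref{eq:mixed} is trivial.
A vector fixed by all $J$ swaps is fixed by their product, so
$1-f\le(1+\ip{\sigma}{\sigma'})/2$.
Thus $\mu\ge\ip{\sigma}{\sigma'}\ge1-2f\ge1/2$.
Since $\sigma\le\Psi+(1-\mu)I$, we also get $\ip{\Psi}{\sigma'}\ge1-4f$.
Applying $\ip{\sigma_S}{\sigma'_S}\le(\ip{\sigma_S}{\sigma_S}+1)/2$ in
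\eqref{eq:product} gives
\begin{equation} \label{eq:self}
\fail(\sigma,\sigma)\le2\fail(\sigma,\sigma'),
\end{equation}
and this holds with no assumption on $f$.
Because $\sigma\otimes\sigma\ge\mu^2\,\Psi\otimes\Psi$, it follows that
$\fail(\Psi,\Psi)\le8f$, and so $1-\ip{\Phi}{\Psi}\le8\kappa f$.
For a unit vector $v$, splitting $v$ into $(I-\Psi)v$ and $\Psi v$ gives
\[
\|(I-\Phi)v\|^2\le2\|(I-\Psi)v\|^2+2(1-\ip{\Phi}{\Psi}).
\]
Averaging over a spectral decomposition of $\sigma'$ yields
$1-\ip{\Phi}{\sigma'}\le8f+16\kappa f$, which is \eqref{eq:mixed}.

Now let $C=4\nu$, and let $\theta$ be the average of $\fail(\sigma_i,\sigma_j)$
over ordered pairs of distinct indices.
Choose $i$ so that the average over $j\ne i$ is at most $\theta$, and let
$\Phi$ be the product state for $\sigma_i$.
By \eqref{eq:self} we have $\fail(\sigma_i,\sigma_i)\le2\theta$.
Hence \eqref{eq:mixed} gives
\[
\sum_{j=1}^{C}(1-\ip{\Phi}{\sigma_j})\le\kappa'(C+1)\theta\le2\kappa'C\theta.
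\]
The tests do not disturb the untested messages, and the output is uniform over
$C/2$ of the messages whichever pairs were tested.
Therefore $1-\ip{\Phi}{\pi}\le4\kappa'\theta$.

It remains to compare $\theta$ with $p$.
Let $X$ be the number of tests that fail, so that $\Ex X=\nu\theta$.
Once the pairs are chosen, the tests are independent.
The probability that two given tests both fail is thus the average of
$\fail(\sigma_i,\sigma_j)\fail(\sigma_{i'},\sigma_{j'})$ over four distinct
indices, which is at most
\[
\frac{\bigl(C(C-1)\theta\bigr)^2}{C(C-1)(C-2)(C-3)}
=\frac{C(C-1)}{(C-2)(C-3)}\,\theta^2\le\frac{\nu}{\nu-1}\,\theta^2 .
\]
The last step uses $C=4\nu$.
So $\Ex X^2\le\nu\theta+\nu^2\theta^2$, and the Cauchy--Schwarz inequality
gives $1-p=\Pr[X>0]\ge\nu\theta/(1+\nu\theta)$.
This rearranges to $p\,\nu\theta\le1-p$, and we conclude that
\[
p\,(1-\ip{\Phi}{\pi})\le4\kappa'p\,\theta\le\frac{4\kappa'}{\nu}(1-p)
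=\frac{1-p}{400}. \qedhere
\]
\end{proof}

\begin{theorem} \label{theorem:copies}
Every many-copy game with parameters $K,\ell,r$ can be converted into an
alternating quantum game with $8\nu K$ turns and messages of $10Kr^2\ell$
qubits.
If a prover has a pure strategy that wins the first game with probability
$1-\eta$, then he has a strategy that wins the second with probability
$1-\eta-1/10$.
\end{theorem}

\begin{proof}
Let $J=10Kr^2$, so that a message consists of $J$ registers of $\ell$ qubits.
Each original move is replaced by $8\nu$ consecutive turns.
The $4\nu$ messages that the mover sends in these turns form a batch, and the
other prover's messages are discarded.
The verifier screens the batches in order, and the sender of the first batch
that fails loses.
If all of them pass, the verifier picks $r$ distinct registers, in random
order, from the output of each screening.
He then runs the original verifier with these registers as the $r$ copies of
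the corresponding move.

Let $P$ be the prover with the given pure strategy.
When that strategy calls for the state $\psi$, he sends $\psi^{\otimes J}$ in
every message of the batch.
The batch passes with certainty and delivers exactly $\psi^{\otimes r}$.
When his opponent completes a batch, $P$ takes the product state
$\Phi=\phi_1\otimes\cdots\otimes\phi_J$ given by Lemma~\ref{lemma:screen}, and
he continues as though the opponent had played
\[
\xi=\frac1J\sum_{j=1}^J\phi_j
\]
in the many-copy game.

Fix all messages of a play.
This also fixes a play of the many-copy game; let $\eta'$ be the probability
that the opponent wins that play, so that $\eta'\le\eta$.
Let $i$ range over the opponent's batches, with $p_i,\pi_i,\Phi_i,\xi_i$ as
above, and put $\varepsilon_i=1-\ip{\Phi_i}{\pi_i}$.
Different batches are in tensor product and are screened independently.
They all pass with probability $p=\prod_ip_i$, and their joint output is then
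$\bigotimes_i\pi_i$.
By Lemma~\ref{lemma:screen},
\[
p\sum_i\varepsilon_i\le\frac1{400}\sum_i(1-p_i)\prod_{j\ne i}p_j
\le\frac1{400},
\]
because the last sum is the probability that exactly one batch fails.

By Fact~\ref{fact:trace}, replacing $\bigotimes_i\pi_i$ with
$\bigotimes_i\Phi_i$ changes the probability of any verdict by at most
$(1-\prod_i(1-\varepsilon_i))^{1/2}\le(\sum_i\varepsilon_i)^{1/2}$.
Next, drawing $r$ of the factors of $\Phi_i$ with replacement would produce
exactly $\xi_i^{\otimes r}$.
Drawing them without replacement changes any probability by at most $r^2/(2J)$
per batch, and hence by at most $1/20$ in total.
The opponent can win only if all his batches pass, so he wins with probability
at most
\begin{equation} \label{eq:play}
p\left(\eta'+\frac1{20}+\Bigl(\sum_i\varepsilon_i\Bigr)^{1/2}\right)
\le\eta'+\frac1{20}+\Bigl(p\sum_i\varepsilon_i\Bigr)^{1/2}
\le\eta'+\frac1{10}.
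\end{equation}
This completes the proof.
\end{proof}

Theorems~\ref{theorem:game} and~\ref{theorem:copies} together give the
trade-off between turns and message length.

\begin{cor} \label{cor:tradeoff}
There is an absolute constant $c$ such that, whenever $k\in\poly$ and $t^{1/k}$
is polynomially bounded,
\[
\cls{ATIME}(a,t)\subseteq
\cls{AQ}\bigl(c\,(a+k),\;c\,(ak)^c\,t^{1/k}\bigr).
\]
\end{cor}

\begin{proof}
The two theorems give a game with $O(a+m)$ turns in which the correct prover
wins with probability $4/5$.
Its messages have at most $(amh)^{c_2}$ qubits, for an absolute integer
constant $c_2$.
Take $m=c_0c_2k$.
Then $h\le2\,t^{1/(c_2k)}$ is polynomially bounded, and
$(amh)^{c_2}\le(2am)^{c_2}\,t^{1/k}$.
\end{proof}

If $a$ is constant and $t$ is a polynomial, then a sufficiently large constant
$k$ gives the following statement about the quantum polynomial hierarchy.

\begin{cor}
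For every $L\in\cls{PH}$ and every $\varepsilon>0$, we have
$L\in\cls{AQ}(O(1),O(n^{\varepsilon}))$.
\end{cor}

\noindent
Classical games with these parameters would let one decide 3SAT in time
$2^{O(n^{\varepsilon})}$ by exhaustive search.
At the other end of the trade-off we obtain our main result.

\begin{cor} \label{cor:main}
$\cls{AQP}=\cls{AEXP}(\poly)$.
\end{cor}

\begin{proof}
Taking $k=\tau$ in Corollary~\ref{cor:tradeoff} shows that
$\cls{ATIME}(a,2^{\tau})\subseteq\cls{AQP}$.

The reverse containment is the usual simulation, as in Ref.~\cite{GSSSY22}.
Consider a game with $k$ turns and $\ell$-qubit messages.
Every $\ell$-qubit density operator is within trace norm $1/(20k)$ of an
operator $BB^{\dagger}/\tr(BB^{\dagger})$, where the entries of $B$ have
integer real and imaginary parts of $O(\ell+\log k)$ bits.
The acceptance probability is 1-Lipschitz in each message with respect to the
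trace norm, and taking maxima and minima preserves this property.
Restricting all $k$ moves to such operators therefore changes the value by at
most $1/20$.
An alternating machine guesses the $k$ matrices with alternating quantifiers,
computes the acceptance probability to within $1/20$ in exponential time, and
compares it with $1/2$.
\end{proof}

%=============================================================================%

\section{A Single Prover with Public Coins} \label{sec:single}

The second part of Theorem~\ref{theorem:read} was proved for random challenges,
so the no-prover can be replaced by coins.
In an \emph{unentangled Arthur--Merlin game}, Arthur and Merlin alternate
polynomially many messages.
Arthur's messages are uniformly random strings.
Merlin's messages are density operators on polynomially many qubits, chosen as
functions of the strings announced so far.
At the end Arthur runs a polynomial-time quantum computation on his strings and
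on the tensor product of Merlin's messages.
As usual, Merlin must be able to achieve acceptance probability at least $2/3$
when $x\in L$, and no more than $1/3$ when $x\notin L$.
If Merlin's messages were classical, or if he could entangle them, these games
would characterize $\cls{PSPACE}$ \cite{JJUW11}.

\begin{theorem}
A language has an unentangled Arthur--Merlin game if and only if it belongs to
$\cls{NEXP}$.
\end{theorem}

\begin{proof}
A nondeterministic exponential-time machine can guess Merlin's message for each
of the exponentially many histories of coins, discretized as in the proof of
Corollary~\ref{cor:main}.
It can then compute the acceptance probability.

Conversely, let $L\in\cls{NEXP}$.
By the theorem of Babai, Fortnow and Lund \cite{BFL91}, there is a
probabilistic polynomial-time checker that makes $Q\in\poly$ nonadaptive
queries to a proof of length $2^m$, for some $m\in\poly$.
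If $x\in L$, it accepts some proof with certainty.
If $x\notin L$, it accepts each proof with probability at most $1/20$.

Suppose first that Arthur receives many copies of each move, and take $h=2$.
Merlin sends a state $\rho\in\dens(\hilb{H}_m)$.
Arthur announces the checker's coins, and the $Q$ queried addresses are then
read from $\rho$ with Arthur supplying random directions.
Arthur performs steps (a) and (b) from the proof of Theorem~\ref{theorem:game},
with $r_0$ and $\gamma$ chosen so that the run is faithful with probability at
least $9/10$.
He accepts if Merlin is not disqualified and the checker accepts the answers.

If $x\in L$, Merlin encodes a correct proof, uses only pure states, and is
accepted with probability at least $9/10$.
If $x\notin L$, acceptance requires that the checker accept $w_\rho$, or that a
valid reading give a wrong answer, or that the run be unfaithful.
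The total probability of these events is at most $1/20+1/20+1/10=1/5$.

Now replace each of Merlin's moves by a batch, as in the proof of
Theorem~\ref{theorem:copies}.
Arthur ignores the coins he announces in the middle of a batch, and he rejects
if any batch fails screening.
The honest Merlin's acceptance probability does not change.
Given any strategy for Merlin, fix the ignored coins.
The states $\xi$ associated with his batches then form a strategy for the
many-copy game, since each depends only on coins already announced.
The bound \eqref{eq:play} holds for every fixed sequence of coins.
Averaging it shows that Merlin succeeds with probability at most
$1/5+1/10<1/3$ when $x\notin L$.
\end{proof}

%=============================================================================%

\section{Conclusion} \label{sec:conclusion}

We have shown that replacing strings by unentangled quantum states raises the
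power of polynomially many alternations from $\cls{PSPACE}$ to
$\cls{AEXP}(\poly)$.
The case of few turns remains open, and we close with some questions about it.
\begin{itemize}
\item
With messages of a fixed length, every few additional turns of our game
multiply the length of the verifiable computation by a polynomial factor.
Is this rate optimal?
A simulation of $k$-turn games with verifiers of size $s$ in space $s^{O(k)}$
would place $\cls{QPH}$, and with it $\cls{QMA}(2)$, in $\cls{PSPACE}$.
\item
Does $\cls{NEXP}$ have alternating quantum games with polylogarithmically many
turns?
Corollary~\ref{cor:tradeoff} gives $n^{\varepsilon}$ turns, by padding, for
suitable $\cls{NEXP}$-complete languages.
\item
Classical Arthur--Merlin games with a constant number of rounds collapse to two
messages.
Does the same hold for unentangled Arthur--Merlin games?
\item
Our constants are far from optimal.
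What is the least number of turns for which 3SAT has bounded-error games with
$n^{1/2-\Omega(1)}$ qubits in total?
\end{itemize}

%=============================================================================%

\end{document}
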